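# Sharp $L^p$–$L^{p'}$, Strichartz and $L^2$ restriction estimates for all smooth surfaces in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every smooth real phase $\varphi$ on $\mathbb R^3\setminus0$ that is homogeneous of degree one, and every $1<p\le2$, we determine exactly the orders $k$ for which the operators $e^{i\varphi(D)}a_k(D)$ map $L^p$ to $L^{p'}$, endpoint included. The underlying dispersive estimate also gives sharp mixed-norm Strichartz estimates for every smooth surface in $\mathbb R^3$. In particular it removes the factorization hypothesis, Condition (R), from the restriction theorem of Ikromov and Müller.

## 1. Introduction

### 1.1. Previous results

Let $\varphi\in C^\infty(\mathbb R^3\setminus0)$ be real and homogeneous of degree one, let $a_k\in S^{-k}_{1,0}$, and put
$$M_k=e^{i\varphi(D)}a_k(D).$$
Such operators solve the Cauchy problem for strictly hyperbolic equations. The problem is to find all $k$ for which $M_k:L^p\to L^{p'}$ is bounded. The answer depends on the geometry of $\Sigma=\{\varphi=1\}$.

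In the terminology of §1.2, the following was known when $\varphi$ does not vanish.

- Sugimoto [16] gave upper bounds for the critical order, sharp in examples, when $\Sigma$ is analytic and has a nonvanishing principal curvature.
- Ikromov and Ikromova [5] found the critical order at such points. In case (N) they assume $m\ge3$ and Condition (R). This condition holds for analytic surfaces but can be destroyed by a flat perturbation.
- Akramov and Ikromov [1] found it in case (A) and, under (R), at points of height at most 2 where both curvatures vanish.

Case (N) with height greater than 2 was left open, and in case (N) these papers do not reach the critical order itself.

Two related problems were also open. Ikromov and Müller [9] proved the sharp $L^p\to L^2$ restriction theorem for finite type surfaces under (R), and Müller asked whether it survives flat perturbations. Li, Wang and Wang [13] recently obtained the non-endpoint range for flat perturbations of $\xi_1^jb(\xi)(\xi_2-\psi(\xi_1))^n$, where $b(0)\neq0$ and $j<n$. Palle [14] found necessary conditions for mixed-norm Strichartz estimates. He proved them sufficient in case (A), and in case (N) with $d<2$ for a class containing the analytic phases.

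We solve the three problems for all smooth surfaces.

### 1.2. The exponent

Let $\phi$ be smooth and real near $0\in\mathbb R^2$, with $\phi(0)=0$ and $\nabla\phi(0)=0$. Suppose first that $\phi$ is of finite type, that is, not flat at $0$.

The Newton polygon $\mathcal N(\phi)$ is the convex hull of the quadrants $\alpha+\mathbb R_+^2$ with $\partial^\alpha\phi(0)\ne0$. The *distance* $d$ is defined by $(d,d)\in\partial\mathcal N(\phi)$. The *principal face* is the smallest face containing $(d,d)$, and the *principal part* is the sum of the Taylor terms on it. The *height* $h$ is the supremum of $d$ over all local coordinates, and coordinates are *adapted* if $d=h$. An edge has *weight* $\kappa$ if it lies on the line $\kappa\cdot\alpha=1$. We write $|\kappa|=\kappa_1+\kappa_2$.

We use the following facts from [18, 7]; see also [9, Chapter 1]. Coordinates are adapted if and only if the principal face is a vertex, an unbounded edge, or a compact edge whose principal part vanishes to order at most $d$ away from the origin. After a linear change of variables, one of two cases holds.

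**(A)** The coordinates are adapted.

**(N)** We have $d<h$. The principal face is a compact edge whose weight $\kappa^0$ has integer ratio $m=\kappa^0_2/\kappa^0_1\ge2$. The principal part vanishes to order $B_0>d$ along a curve $\xi_2=c\xi_1^m$ with $c\neq0$. There is a smooth $\psi(\xi_1)=c\xi_1^m+O(\xi_1^{m+1})$ such that
$$\tilde\phi(\xi_1,y)=\phi(\xi_1,y+\psi(\xi_1))$$
is in adapted coordinates.

Let $0\le\theta\le1$. Define $\sigma(\theta)=0$ if $\phi$ is flat, and $\sigma(\theta)=\theta/h$ in case (A). In case (N), call $\kappa$ *admissible* if $\kappa_2\ge m\kappa_1\ge0$ and $\kappa\cdot\alpha\ge1$ on $\mathcal N(\tilde\phi)$, and define
$$\sigma(\theta)=\min_{\kappa\text{ admissible}}\sigma_\kappa(\theta),\qquad \sigma_\kappa(\theta)=\kappa_2-m\kappa_1+(m+1)\kappa_1\theta. \tag{1.1}$$
The minimum is attained either at $\kappa^0$, where $\sigma_{\kappa^0}(\theta)=\theta/d$, or at the weight of an edge of $\mathcal N(\tilde\phi)$ with $\kappa_2>m\kappa_1$.

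For example, if $\phi-(\xi_2-\xi_1^m)^n$ is flat and $m,n\ge2$, then $\sigma(\theta)=\min\{\frac{m+1}{mn}\theta,\frac1n\}$.

### 1.3. Results

Throughout, $\theta=1/p-1/p'$.

**Theorem 1.** There is a neighbourhood $U$ of $0$ such that, for $a\in C_c^\infty(U)$ and $1<p\le2$,
$$\|e^{i\lambda\phi(D)}a(D)\|_{L^p(\mathbb R^2)\to L^{p'}(\mathbb R^2)}\le C(1+|\lambda|)^{-\sigma(\theta)}.$$
If $a(0)\ne0$, the exponent cannot be increased.

Given a direction $\omega\in S^2$, choose linear coordinates with $\omega=(0,0,1)$. Let $\phi_\omega$ be $\varphi(\cdot,1)$ minus its affine Taylor polynomial at $0$, and let $\sigma^\omega$ be the exponent of $\phi_\omega$.

**Theorem 2.** Let $1<p\le2$. The operators $M_k$ map $L^p(\mathbb R^3)$ to $L^{p'}(\mathbb R^3)$ for all $a_k$ supported in a sufficiently small conic neighbourhood of $\omega$ if and only if
$$k\ge3\theta-\sigma^\omega(\theta).$$
They do so for all $a_k\in S_{1,0}^{-k}$ if and only if this holds for every $\omega$.

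Here $\varphi$ may vanish. When $\varphi(\omega)>0$, one can compute $\sigma^\omega$ from the graph function of $\Sigma$ instead (see §7). The formulas of [5] and [1] in case (N) correspond to the polygons of $y^2+\xi_1^n$ and $\xi_1y^2+\xi_1^n$.

**Theorem 3.** Let $a\in C_c^\infty(U)$ with $a(0)\ne0$, and let $2\le r<\infty$, $1\le q\le\infty$. Then
$$\|e^{it\phi(D)}a(D)f\|_{L^q_tL^r_x}\lesssim\|f\|_2\quad\Longleftrightarrow\quad \frac2q\le\sigma\Big(1-\frac2r\Big).$$

Thus Palle's necessary conditions are always sufficient when $r<\infty$. In case (N) with $q=r$, the condition reads
$$q\ge\max_{\kappa\text{ admissible}}\frac{2(1+(m+1)\kappa_1)}{|\kappa|}=2h^{\rm res}+2,$$
where $h^{\rm res}$ is the restriction height of [9]. Duality gives the following.

**Corollary 4.** The restriction theorem of Ikromov and Müller holds, endpoint included, for every smooth finite type surface in $\mathbb R^3$. Condition (R) is unnecessary.

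### 1.4. Method

The key exponent is $p'=6$, that is, $\theta=2/3$. Section 3 proves a loss-free variant of planar $L^6$ decoupling. Section 4 bounds a polynomial phase at this exponent by the area of its largest flat triangle. Section 5 combines the two in a stopping-time argument. This yields an endpoint estimate near a curved root that is stable under *all* small smooth perturbations, so no factorization is needed. Section 6 concludes with a Newton polygon decomposition as in [6, 9].

Besides §1.2 and classical tools [15], we use Bourgain–Demeter decoupling [3], Karpushkin's theorem [10] and, in case (A) only, the uniform decay estimate of [8]. Each is stated where it is used.

## 2. Preliminaries

Write $N_\theta(\mu)$ for the $L^p\to L^{p'}$ norm of $\mu(D)$. The following facts are standard.

**(P1)** $N_\theta(\mu)$ is log-convex in $\theta$, with $N_0(\mu)=\|\mu\|_\infty$ and $N_1(\mu)=\|\check\mu\|_\infty$.

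**(P2)** $N_\theta(\mu)=|\det A|^\theta N_\theta(\mu\circ A)$ for invertible affine $A$. Adding an affine function to the phase of $\mu$ does not change $N_\theta$.

**(P3)** $N_\theta(b\mu)\le\|\check b\|_1N_\theta(\mu)$. If $\theta<1$ and $\Pi$ is an intersection of boundedly many half-planes, then $N_\theta(1_\Pi\mu)\lesssim N_\theta(\mu)$.

**(P4)** Let $\theta<1$, and let the $\mu_j$ be supported in successive dyadic shells, either for a family of anisotropic dilations or in one coordinate. Then $N_\theta(\sum\mu_j)\lesssim\sup N_\theta(\mu_j)$. This follows from Littlewood–Paley theory, since $1<p\le2\le p'<\infty$.

We fix a smooth $\chi$ that equals 1 on $[-1,1]$ and is supported in $[-2,2]$.

Say that $G$ has *stable decay $\beta$ in $N_\theta$ at $x$* if, for some $n$,
$$N_\theta(e^{i\lambda\phi}a)\le C\|a\|_{C^n}\lambda^{-\beta}\qquad(\lambda\ge1)$$
for all $\phi$ sufficiently $C^n$-close to $G$ and all $a$ supported sufficiently near $x$. The same bound then holds for nearby pairs $(G,x)$. So on a compact family of pairs all constants may be chosen uniformly. We use this, and partitions of unity, without comment.

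By van der Corput's lemma, a nonzero derivative of order $j\ge2$ gives stable decay $1/j$ in $N_1$.

**Stationary phase (SP).** Suppose that, on a fixed square around $\operatorname{supp}a$, the derivatives of $\Psi(u,w)$ of order at least 2 are $O(L)$ and $|\Psi_{uu}|\gtrsim L$. Let $u_c(w)$ be the critical point in $u$, where it exists, and put $\tilde\Psi(w)=\Psi(u_c(w),w)$. If $|\tilde\Psi^{(B)}|\gtrsim L'$, with $B\ge2$ and $1\le L'\lesssim L$, then
$$\Big|\iint e^{i\Psi}a\Big|\lesssim L^{-1/2}L'^{-1/B}.$$
Indeed, the $u$-integral is $L^{-1/2}e^{i\tilde\Psi}\tilde a+O(L^{-1})$ with $\tilde a$ bounded in $C^1$, and van der Corput's lemma applies in $w$.

**Taylor splitting.** Write $a=\sum a_\nu$, a sum of $O(\lambda^{2/n})$ bumps adapted to discs of radius $\lambda^{-1/n}$. Let $g$ be bounded in $C^n$, and let $g_\nu$ be its Taylor polynomial of degree $n-1$ at the centre of the $\nu$th disc. Then $b_\nu=e^{i\lambda(g-g_\nu)}a_\nu$ satisfies $\|b_\nu\|_{C^3}\lesssim\lambda^{3/n}$ and $\|\check b_\nu\|_1\lesssim1$.

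**Lemma 2.1.** Let $G$ be analytic. Suppose that, in some analytic coordinates $(u,z)$ centred at $x$, the difference between $G$ and its tangent affine function is
$$u^jb_1(u)+z^Bb_2(u,z),\qquad j,B\ge2,\quad b_1(0)b_2(0)\ne0.$$
Then $G$ has stable decay $\beta$ in $N_1$ at $x$ for every $\beta<1/j+1/B$.

*Proof.* Subtract the affine function. By §1.2 the height of $G$ is $(1/j+1/B)^{-1}$. Karpushkin's theorem ([10]; see also [8, §1]) states that
$$\Big|\int e^{i\lambda(G+g)}a\Big|\lesssim\|a\|_{C^3}\lambda^{-1/h(G)}\log(2+\lambda),$$
uniformly for real analytic $g$ that are small on a complex neighbourhood of $x$, and for $a$ supported near $x$.

If $g$ is only small in $C^n$, apply this to each $g_\nu,b_\nu$ of the Taylor splitting. The total loss is $\lambda^{5/n}$, and $n$ may be taken large. Finally, $N_1$ involves an additional linear term in the phase. If it is small, absorb it in $g$. Otherwise integrate by parts. ∎

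## 3. Summing along a curve without loss

A *standard arc* is the graph of a function $\psi$ on an interval of length $O(1)$, with $|\psi''|\sim1$ and $|\psi'''|\lesssim1$. Its *$\rho$-caps* are
$$\tau_j=\{(u,v):|u-j\rho^{1/2}|\le C\rho^{1/2},\ |v-\psi(u)|\le C\rho\},$$
where $C$ is any fixed constant. Let $F=\sum F_j$ with $\operatorname{supp}\widehat{F_j}\subset\tau_j$, and write $\|F\|_{s,r}=(\sum\|F_j\|_r^s)^{1/s}$.

Let $P_j$ be a smooth Fourier multiplier that equals 1 on $\tau_j$ and is adapted to a comparable parallelogram. Since $C$ is arbitrary, inequalities for $(F_j)$ apply to $(P_jf_j)$ for arbitrary $f_j$. They can therefore be interpolated and dualized.

The decoupling theorem [3] states that
$$\|F\|_6\lesssim_\varepsilon\rho^{-\varepsilon}\|F\|_{2,6}. \tag{3.1}$$
We remove the loss by lowering the exponent on the right. For other recent loss-free estimates for the parabola, which we do not use, see [4, 19].

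**Theorem 3.1.** For $2\le r<6$,
$$\|F\|_6\lesssim_r\rho^{\frac32(\frac1r-\frac16)}\|F\|_{2,r}.$$

We first show, by a variant of Tomas's argument, that (3.1) has no loss on small sets.

**Lemma 3.2.** Let $\rho=D^{-2}$ with $D\in\mathbb N$, and let $|\psi'|\lesssim1$. If $\Omega$ is a union of $O(D^{1/2})$ unit lattice squares, then $\|F\|_{L^6(\Omega)}\lesssim\|F\|_{2,6}$.

*Proof.* Tile the plane by lattice squares $Q$ of side $D$. The lemma follows by interpolation from
$$\sup_Q\|F\|_{L^6(Q\cap\Omega)}\lesssim D^{1/2}\|F\|_{2,\infty},\qquad \Big(\sum_Q\|F\|^2_{L^6(Q\cap\Omega)}\Big)^{1/2}\lesssim D^{-1}\|F\|_{2,2}.$$

For the first bound, take a Schwartz function $\eta_Q$ adapted to $Q$, with $|\eta_Q|\ge1$ on $Q$ and spectrum in the disc of radius $1/D$. The Stein–Tomas theorem and orthogonality give
$$\|\eta_QF\|_6\lesssim D^{-1/2}\|\eta_QF\|_2\lesssim D^{-1/2}\Big(\sum_j\|\eta_QF_j\|_2^2\Big)^{1/2}\lesssim D^{1/2}\|F\|_{2,\infty}.$$

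For the second, let $g$ be supported in $\Omega$ and put $g_Q=g1_Q$. Let $\nu$ be the measure $du$ on a vertical translate of the arc. Expand $|\hat g|^2$ in pairs $Q,Q'$. Use Stein–Tomas for equal or adjacent squares, and $|\hat\nu(x)|\lesssim|x|^{-1/2}$ for the others. This gives
$$\int|\hat g|^2d\nu\lesssim\sum_Q\|g_Q\|_{6/5}^2+D^{-1/2}\|g\|_1^2.$$
Summing over the unit squares $S$ of $\Omega$, we have
$$\|g\|_1^2\lesssim D^{1/2}\sum_S\|g\|^2_{L^{6/5}(S)}\le D^{1/2}\sum_Q\|g_Q\|^2_{6/5}.$$
Integration over translates of size $O(D^{-2})$ now gives $\sum_j\|P_j^*g\|_2^2\lesssim D^{-2}\sum_Q\|g_Q\|_{6/5}^2$. This is the dual of the second bound. ∎

*Proof of Theorem 3.1.* Dilate the frequency variables by $(\rho^{-1/2},\rho^{-1})$. The arc becomes the graph of a function $\Gamma$ with $|\Gamma''|\sim1$, the caps have area $\sim1$, and the claim becomes $\|F\|_6\lesssim\|F\|_{2,r}$. By Bernstein's inequality we may assume $r>3$.

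Fix a large constant $K$. Let $I,J$ be blocks of $D$ consecutive indices, at distance between $KD$ and $4KD$. Write $F_I=\sum_{j\in I}F_j$.

*Step 1.* We claim that
$$\|F_IF_J\|_3\lesssim\|F_I\|_{2,r}\|F_J\|_{2,r}. \tag{3.2}$$
The slopes of $\Gamma$ over $I$ and $J$ differ by $\gtrsim D$. So the spectrum of $F_I$ meets any reflected translate of the spectrum of $F_J$ in area $O(1/D)$. Cauchy–Schwarz and Plancherel give
$$\|F_IF_J\|_2\lesssim D^{-1/2}\|F_I\|_{2,2}\|F_J\|_{2,2}. \tag{3.3}$$
Normalize both factors on the right of (3.2) to be 1. Interpolating (3.3) with the product of two copies of (3.1), we get
$$\int|F_IF_J|^q\lesssim D^{q-3+\varepsilon},\qquad \frac1q=\frac14+\frac1{2r}.$$
Here $q<3$. Hence the set where $|F_IF_J|\le D^{5/6}$ contributes $O(D^{-(3-q)/6+\varepsilon})=O(1)$ to $\int|F_IF_J|^3$.

For the remaining set, rescale the arc containing $I$ and $J$ to a standard arc with $|\psi'|\lesssim1$ and $\rho=D^{-2}$. This multiplies physical areas by $D^3$. The spectrum of $F_IF_J$ now has bounded diameter, so the sum over unit squares satisfies
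$$\sum_S\sup_S|F_IF_J|^q\lesssim\int|F_IF_J|^q\lesssim D^{q+\varepsilon}.$$
The remaining set therefore meets $O(D^{q/6+\varepsilon})=O(D^{1/2})$ unit squares. Apply Lemma 3.2 to $F_I$ and $F_J$ there, scale back, and use $\|F_j\|_6\lesssim\|F_j\|_r$. This proves (3.2).

*Step 2.* Interpolating (3.3) with $\|F_IF_J\|_\infty\le\|F_I\|_{1,\infty}\|F_J\|_{1,\infty}$ gives
$$\|F_IF_J\|_3\lesssim D^{-1/3}\|F_I\|_{3/2,3}\|F_J\|_{3/2,3}.$$
Interpolate this with (3.2), taken at an exponent between $r$ and 6. For some $s<2$ we obtain
$$\|F_IF_J\|_3\lesssim D\,b_Ib_J,\qquad b_I=\Big(\frac1D\sum_{j\in I}\|F_j\|_r^s\Big)^{1/s}. \tag{3.4}$$

*Step 3.* We sum over scales as in [17, 2]. Assume $\|F\|_{2,r}=1$. A Whitney decomposition writes $F^2$ as a sum of two kinds of terms:

- products $F_jF_{j'}$ with $|j-j'|\lesssim K$, whose sum is $O(1)$ in $L^3$;
- products $F_IF_J$ of dyadic blocks as above, each block occurring $O(1)$ times.

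On the spectrum of $F_IF_J$, the first coordinate $X$ lies in an interval of length $O(D)$, and the second coordinate $Y$ satisfies $|Y-2\Gamma(X/2)|\sim K^2D^2$. On that interval $2\Gamma(X/2)$ is affine up to $O(D^2)$. For large $K$ these spectra therefore lie in parallelograms whose slight dilates have bounded overlap, across all scales. Interpolation between $L^2$ orthogonality and the triangle inequality in $L^\infty$ gives
$$\|F\|_6^3\lesssim1+\sum_{I,J}\|F_IF_J\|_3^{3/2}\lesssim1+\sum_j\sum_{I\ni j}|I|^{1/2}b_I^3.$$
Put $b_j^*=\sup_{I\ni j}b_I$. Since $b_I\le\min(b_j^*,|I|^{-1/2})$, the inner sum is $O((b_j^*)^2)$. Finally $\sum_j(b_j^*)^2\lesssim1$ by the maximal theorem, because $s<2$. ∎

**Corollary 3.3.** Let $\mu_j$ be supported in the $\rho$-cap $\tau_j$.

(a) $N_{2/3}(\sum\mu_j)\lesssim_\varepsilon\rho^{-\varepsilon}\sup N_{2/3}(\mu_j)$.

(b) Let $A_j$ be affine with $|\det A_j|=\rho^{3/2}$, and let $L\ge1$. If $|\mu_j|\lesssim1$ and $N_{2/3}(\mu_j\circ A_j)\lesssim L^{-\beta}$, then $N_{2/3}(\sum\mu_j)\lesssim\rho L^{-\beta'}$ for every $\beta'<\beta$.

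*Proof.* Write $\sum\mu_j(D)g=\sum\mu_j(D)P_jg$. Applying (3.1) to the output and its dual to the input gives (a). Using Theorem 3.1 instead, with $\theta=1-2/r<2/3$, gives
$$N_{2/3}\Big(\sum\mu_j\Big)\lesssim\rho^{1-3\theta/2}\sup N_\theta(\mu_j)=\rho\sup N_\theta(\mu_j\circ A_j)\lesssim\rho L^{-3\theta\beta/2}.$$
Take $\theta$ close to $2/3$. ∎

## 4. Polynomial phases at $p'=6$

The idea of decoupling along the zero set of the Hessian comes from Li and Yang [12] and Li [11].

Let $T_0$ be an equilateral triangle of area 1. For a triangle $T$, let $\phi_T$ be $\phi$ composed with an affine bijection $T_0\to T$. Call $T$ *flat for $\phi$* if $\sup_{T_0}|D^2\phi_T|\le1$. Let $\mathcal F(\phi)$ be the supremum of the areas of flat triangles in $T_0$, and put
$$\mathcal D(\phi)=\sup_{T_0}|D^2\phi|+\sup_{T_0}|\det D^2\phi|.$$

**Theorem 4.1.** For real polynomials $\phi$ of degree at most $n$,
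$$N_{2/3}(1_{T_0}e^{i\phi})\le C_{n,\varepsilon}(1+\mathcal D(\phi))^\varepsilon\mathcal F(\phi)^{2/3}.$$

**Lemma 4.2.** $\mathcal F(\phi)\gtrsim_n(1+\mathcal D(\phi))^{-1/2}$.

*Proof.* Let $\Lambda=\sup_{T_0}|D^2\phi|$ and $\Lambda'=\mathcal D(\phi)/\Lambda$. We may assume $\Lambda>1$, so that $1\le\Lambda'\lesssim\Lambda$. By equivalence of norms on polynomials, there are a disc in $T_0$ of radius $\sim1$ and orthonormal coordinates at its centre such that $|\phi_{uu}|\sim\Lambda$ on the disc and $\phi_{uv}(0)=0$.

Put $g_1=\phi_{uv}/\phi_{uu}$ and $g_2=\det D^2\phi/\phi_{uu}$. On the disc, $|\nabla g_1|\lesssim1$ and $|g_2|+|\nabla g_2|\lesssim\Lambda'$. Direct differentiation gives
$$\partial_vg_1=g_1\partial_ug_1+\partial_ug_2/\phi_{uu}.$$
By Gronwall's inequality, $|g_1(0,v)|\lesssim\Lambda'/\Lambda$. Hence $|g_1|\lesssim(\Lambda'/\Lambda)^{1/2}$ for $|u|\le\Lambda^{-1/2}$. In that region
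$$|\phi_{uv}|\lesssim(\Lambda\Lambda')^{1/2},\qquad|\phi_{vv}|=|g_2+g_1^2\phi_{uu}|\lesssim\Lambda'.$$
So half of a rectangle with sides $c\Lambda^{-1/2}$ and $c\Lambda'^{-1/2}$ is flat, for small $c>0$. ∎

**Lemma 4.3.** Let $Q\not\equiv0$ be a real polynomial with zero set $Z$. There is $c>0$ such that, for all large $K$, the triangle $T_0$ splits into a polygonal set $E$ with $\overline E\cap Z=\emptyset$ and finitely many triangles $T$, with
$$|T|+\sup_T|Q|\lesssim K^{-c},\qquad N_{2/3}\Big(\sum_T1_T\mu\Big)\lesssim_\varepsilon K^\varepsilon\sup_TN_{2/3}(1_T\mu)$$
for all $\mu$. The constants may depend on $Q$.

*Proof.* After a rotation, $Q$ has constant leading coefficient in $v$. A finite set $\mathcal E$ cuts the projection of $T_0$ into intervals over which $Z$ is a disjoint union of bounded analytic graphs. We can arrange that each graph is either affine or has nonvanishing second derivative. The graphs have Puiseux expansions at the points of $\mathcal E$.

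Over the $K^{-1}$-neighbourhood of $\mathcal E$, cover $Z$ by $O(1)$ disjoint rectangles of size $2K^{-1}\times K^{-c}$. Split the rest of the projection into $O(\log K)$ intervals $J$ with $|J|\sim\operatorname{dist}(J,\mathcal E)$.

On $J$, a non-affine graph $\psi$ satisfies $|\psi''|\sim|J|^b$ and $|\psi'''|\lesssim|J|^{b-1}$ for some $b>-2$. It is thus an affine image of a standard arc. Cover it by consecutive parallelograms with vertical sides, comparable to its $K^{-C}$-caps. Cover an affine graph by one parallelogram of height $K^{-C}$. In every case, leave a vertical margin around $Z$.

Distinct graphs over $J$ are separated by a fixed power of $1/K$, so the parallelograms are disjoint when $C$ is large. Intersect them and the rectangles with $T_0$, and cut each intersection into $O(1)$ triangles. Apply Corollary 3.3(a) to each curved graph over each $J$, and sum the $O(\log K)$ contributions. ∎

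*Proof of Theorem 4.1.* Put
$$\mathcal R(\phi)=\frac{N_{2/3}(1_{T_0}e^{i\phi})}{(1+\mathcal D(\phi))^{\varepsilon}\mathcal F(\phi)^{2/3}}.$$
By Lemma 4.2, $\mathcal R$ is bounded on $\{\mathcal D\le j\}$ for each $j$. Choose $\phi_j$ in this set attaining at least half the supremum. If the theorem fails, then $\mathcal R(\phi_j)\to\infty$, and hence $\mathcal D_j=\mathcal D(\phi_j)\to\infty$.

Let $\Lambda_j=\sup_{T_0}|D^2\phi_j|$. Along a subsequence,
$$D^2\phi_j/\Lambda_j\to M\not\equiv0,\qquad\det D^2\phi_j/\mathcal D_j\to H,\qquad\Lambda_j/\mathcal D_j\to t.$$
If $t=0$ then $H\not\equiv0$. Apply Lemma 4.3 with $Q=\operatorname{tr}M^2$ if $t>0$, and with $Q=H\operatorname{tr}M^2$ if $t=0$. Let $j$ be large in terms of $K$.

Near each point of $\overline E$ there is a direction $e$ with $|\partial_e^2\phi_j|\gtrsim_K\Lambda_j$. If $t>0$, apply van der Corput's lemma. If $t=0$, apply (SP), where
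$$|\tilde\Psi''|=|\det D^2\phi_j/\partial_e^2\phi_j|\gtrsim_K\mathcal D_j/\Lambda_j.$$
In both cases the smoothly localized multiplier has $N_1\lesssim_K\mathcal D_j^{-1/2}$. By (P1), (P3) and Lemma 4.2,
$$N_{2/3}(1_Ee^{i\phi_j})\le C_K\mathcal F(\phi_j)^{2/3}.$$

For the triangles $T$ we have
$$\mathcal D((\phi_j)_T)\lesssim\sup_T|D^2\phi_j|+|T|^2\mathcal D_j\lesssim K^{-c/2}\mathcal D_j.$$
If $t>0$, this holds because $|M|\lesssim K^{-c/2}$ on $T$. If $t=0$, it holds because $\Lambda_j=o(\mathcal D_j)$. For large $K$ it follows that $\mathcal R((\phi_j)_T)\le2\mathcal R(\phi_j)$. Also $|T|\mathcal F((\phi_j)_T)\le\mathcal F(\phi_j)$.

Now (P2) and Lemma 4.3, with loss $K^{c\varepsilon/4}$, give
$$\mathcal R(\phi_j)\le C_K+CK^{-c\varepsilon/4}\mathcal R(\phi_j),$$
where $C$ is independent of $K$ and $j$. For large $K$ this contradicts $\mathcal R(\phi_j)\to\infty$. ∎

**Corollary 4.4.** Let $G$ be smooth near $x$. Suppose that every direction is an axis of some affine coordinate system centred at $x$ in which $G$, minus its affine Taylor polynomial, has Newton distance less than $d_0$. Then $G$ has stable decay $\beta$ in $N_{2/3}$ at $x$ for some $\beta>2/(3d_0)$.

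*Proof.* For a direction $e_0$, let $(e_0,e')$ be the basis given by the hypothesis. The derivatives $\partial_e^i\partial_{e'}^j\phi(x')$ indexed by the vertices of the corresponding polygon stay away from zero when $(\phi,x',e)$ is near $(G,x,e_0)$. Finitely many such neighbourhoods cover all directions. Let $d_1<d_0$ be the largest of the associated distances.

Let $T$ be a small triangle near $x$, with longest side of length $\ell$ in direction $e$ and with height $\ell'$. Let $\phi$ be a polynomial of degree less than $n$ that is close to $G$ on $T$ in the above sense. Equivalence of norms gives, for $x'\in T$,
$$\sup_{T_0}|D^2\phi_T|\gtrsim_n\max_{i+j\ge2}|\partial_e^i\partial_{e'}^j\phi(x')|\,\ell^i\ell'^j\gtrsim(\ell\ell')^{d_1}.$$
So such triangles, if flat for $\lambda\phi$, have area $O(\lambda^{-1/d_1})$.

For smooth $\phi$ close to $G$ and large $\lambda$, use the Taylor splitting of $\phi$. Enclose each disc in a comparable triangle, rescale it to $T_0$, and apply Theorem 4.1 and (P3). The total is $O(\lambda^{2/n+2\varepsilon-2/(3d_1)})$. Take $n$ large and $\varepsilon$ small. ∎

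## 5. Curved strips

Fix a polynomial $\Phi_0(u,w)$, a smooth function $\psi_0$, and a point $(u_0,w_0)$ with $\psi_0''(u_0)\ne0$. Suppose that $\partial_w^B\Phi_0(u_0,w_0)\neq0$ for some $B\ge2$, and let $B$ be the least such integer. Consider
$$\mu(u,v)=(e^{i\Lambda\Phi}a)\Big(u,\frac{v-\psi(u)}\delta\Big),\qquad\Lambda\ge1. \tag{5.1}$$
A bound holds *stably* if, for some $n$, it holds uniformly under these conditions:

- $(\Phi,\psi)$ is sufficiently $C^n$-close to $(\Phi_0,\psi_0)$;
- $\delta>0$ is sufficiently small;
- $a$ is bounded in $C^n$ and supported sufficiently near $(u_0,w_0)$.

**Proposition 5.1.** The following bounds hold stably, for $2/3\le\theta\le1$.

(i) If $\partial_w\Phi_0(u_0,w_0)\ne0$ and $\beta<1/2+1/B$, then $N_\theta(\mu)\lesssim\delta\Lambda^{-\theta\beta}$.

(ii) In all cases, $N_\theta(\mu)\lesssim\delta\Lambda^{-1/B}$.

*Proof.* By (P1) it suffices to treat $\theta=2/3$ and $\theta=1$. Replacing $\psi$ by $\psi+\delta w_0$, we may take $w_0=0$. Put
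$$\gamma=\psi_0''(u_0)/2,\qquad F=\Phi_0(u_0,\cdot),\qquad\phi(u,v)=\Phi\big(u,(v-\psi(u))/\delta\big).$$
For $u_1$ near $u_0$ and $0<\rho\le1$, let $\ell=(\delta\rho)^{1/2}$ and
$$A_{u_1,\rho}(U,V)=\big(u_1+\ell U,\ \psi(u_1)+\ell\psi'(u_1)U+\ell^2V\big).$$
This map normalizes a $\delta\rho$-cap and has determinant $(\delta\rho)^{3/2}$. We have
$$\phi\circ A_{u_1,\rho}=\Phi\big(u_1+\ell U,\ \rho(V-\psi_*(U))\big), \tag{5.2}$$
where $\psi_*$ is a small perturbation of $\gamma U^2$ on bounded sets.

**Proof of (i).** Split $\mu$ smoothly in $u$ into $O(\delta^{-1/2})$ pieces $\mu_j$ on $\delta$-caps, and use (5.2) with $\rho=1$. Each rescaled phase is a small perturbation of $F(V-\gamma U^2)$. Each rescaled amplitude lies near a fixed arc of the parabola $V=\gamma U^2$.

At the point of this arc with $U=U_1$, put $z=V-\gamma U^2$. Modulo affine functions of $(U,V)$,
$$F(z)=-\gamma F'(0)(U-U_1)^2+z^Bb(z),\qquad b(0)\ne0.$$
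By Lemma 2.1, the rescaled pieces have $N_1\lesssim\Lambda^{-\beta}$ for every $\beta<1/2+1/B$. The triangle inequality gives (i) at $\theta=1$, and Corollary 3.3(b) gives it at $\theta=2/3$.

**Proof of (ii).** At $\theta=1$, use van der Corput's lemma in $w$. At $\theta=2/3$, part (i) suffices if $F'(0)\ne0$, since $\frac23(\frac12+\frac1B)>\frac1B$. So assume
$$F(w)=F(0)+bw^B+O(w^{B+1}),\qquad b\ne0.$$

*Step 1: centring the strip.* Define $\mathcal Z\phi=\partial_v^{B-1}\phi$ if $B\ge3$, and $\mathcal Z\phi=\det D^2\phi$ if $B=2$. In the variables $(u,w)$ this is a constant multiple of
$$\partial_w^{B-1}\Phi,\qquad\text{respectively}\qquad\psi''\Phi_{ww}\Phi_w-\delta\det D^2\Phi.$$
For the unperturbed data with $\delta=0$, this function has a simple zero in $w$ at $(u_0,0)$. So its zero set is a graph $w=W(u)$, where $W$ has bounded derivatives and is small near $u_0$.

Replace $\psi$ by $\psi+\delta W$, and shift $w$ accordingly in $\Phi$ and $a$. This leaves $\phi$ and $\mu$ unchanged, and now $\mathcal Z\phi=0$ on $v=\psi(u)$. The new $\Phi$ has bounded derivatives, and $\Phi(u_1,\cdot)$ is close to $F$. These are the only properties of $\Phi$ used below.

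*Step 2: rescaling.* Let $\phi_{u_1,\rho}$ be $\rho^{-B}\phi\circ A_{u_1,\rho}$ minus its affine Taylor polynomial at $0$. Then
$$\phi_{u_1,\rho}(U,V)=\rho^{-B}\phi_{u_1,1}(\rho^{1/2}U,\rho V).$$
Near $0$, the function $\phi_{u_1,1}$ is a small perturbation of $F(V-\gamma U^2)-F(0)$.

Give $U^iV^j$ the weight $i+2j$. Let $\mathcal Q$ be the span of the non-affine monomials of weight less than $2B$, with a fixed norm. Let $Q_{u_1,\rho}\in\mathcal Q$ be the corresponding part of the Taylor series of $\phi_{u_1,\rho}$. Put $P_0=b(V-\gamma U^2)^B$, and fix a closed square $S$ containing $\{|U|\le2,\ |V-\gamma U^2|\le3\}$. For small $\rho$, Taylor's theorem gives, on a fixed neighbourhood of $S$,
$$\|\phi_{u_1,\rho}-P_0-Q_{u_1,\rho}\|_{C^n}\le C_n\rho^{1/2}+o(1). \tag{5.3}$$
Here $o(1)$ tends to zero with $\delta$, $|u_1-u_0|$ and the size of the perturbation, uniformly in $\rho$.

*Step 3: the model phases.* Let $P=P_0+Q$ with $Q\in\mathcal Q$, and suppose that $\mathcal ZP=0$ on the parabola $V=\gamma U^2$. We claim that $P$ has stable decay greater than $1/B$ in $N_{2/3}$ at every point $X$, unless $Q=0$ and $X$ lies on the parabola.

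Every direction is an axis of one of the coordinate systems
$$U'=U-X_1,\qquad V'=V-X_2-tU'\qquad(t\in\mathbb R).$$
In each, the part of $P$ of top weight is $b(V'-\gamma U'^2)^B$. So the Newton polygon contains the segment from $(0,B)$ to $(2B,0)$, which has $(2B/3,2B/3)$ as an interior point. If any non-affine term of lower weight is present, the distance is less than $2B/3$.

Corollary 4.4 therefore proves the claim, unless for some $t$
$$P=b(V'-\gamma U'^2)^B+\text{affine}.$$
In that case $\mathcal ZP$ is a nonzero multiple of $V'-\gamma U'^2$. Since it vanishes on the parabola, $V'-\gamma U'^2=V-\gamma U^2$. Thus $X$ lies on the parabola and $Q=0$.

*Step 4: choice of constants.* Suppose that the error in (5.3) is at most 1, with $n\ge 2B$, and that $\|Q_{u_1,\rho}\|\le1$. Then
$$\|Q_{u_2,\rho/4}\|\le C_0\qquad\text{for }|u_2-u_1|\le\ell, \tag{5.4}$$
where $C_0\ge1$ depends only on $B,b,\gamma$. Indeed, modulo affine functions, $\phi_{u_2,\rho/4}$ is $4^B\phi_{u_1,\rho}$ composed with a bounded affine map that sends $0$ into $S$.

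Consider pairs $(Q,X)\in\mathcal Q\times S$ such that
$$\|Q\|\le C_0,\qquad\text{and either }\|Q\|\ge1\text{ or }|X_2-\gamma X_1^2|\ge1/8. \tag{5.5}$$
Those for which $\mathcal Z(P_0+Q)$ vanishes on the parabola form a compact set $\mathcal C$. By Step 3 they have a common stable decay $\beta>1/B$.

By Step 1, $\mathcal Z\phi_{u_1,\rho}$ vanishes on $V=\psi_*(U)$. So if $(Q_{u_1,\rho},X)$ satisfies (5.5), its distance to $\mathcal C$ tends to zero with $\psi_*-\gamma U^2$ and the error in (5.3), by compactness.

We can therefore fix a small $\rho_0$, and then make the $o(1)$ terms small, so that for $\rho\le\rho_0$ the decay $\beta$ holds uniformly for $\phi_{u_1,\rho}$ near all such $X$. Shrinking $\delta$, the perturbation and the support further, we also have $\|Q_{u_1,\rho_0}\|<1$ for all relevant $u_1$, and $|w|\le\rho_0$ on $\operatorname{supp}a$.

*Step 5: the stopping time.* Let $\rho_k=4^{-k}\rho_0$, and let $k_*$ be the first $k\ge0$ with $\Lambda\rho_k^B<1$. Cut the $u$-range into intervals of length $(\delta\rho_0)^{1/2}$. These form generation 0. Treat an interval $I$ of generation $k$, with centre $u_1$, as follows.

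- If $k=k_*$ or $\|Q_{u_1,\rho_k}\|\ge1$, stop and put $\mu_I=1_I(u)\chi(w/\rho_k)\mu$.
- Otherwise put $\mu_I=1_I(u)[\chi(w/\rho_k)-\chi(w/\rho_{k+1})]\mu$, and pass both halves of $I$ to generation $k+1$.

Then $\mu=\sum_I\mu_I$. The pieces of generation $k$ lie in $\delta\rho_k$-caps of one standard arc.

For $k<k_*$, (5.4) shows that (5.5) holds on the support of each rescaled piece. By Step 4 and (P3),
$$N_{2/3}(\mu_I\circ A_{u_1,\rho_k})\lesssim(\Lambda\rho_k^B)^{-\beta}.$$
For $k=k_*$ this norm is $O(1)$ by (P1). Apply Corollary 3.3(b) to each generation, with $1/B<\beta'<\beta$:
$$N_{2/3}(\mu)\lesssim\delta\rho_{k_*}+\sum_{k<k_*}\delta\rho_k(\Lambda\rho_k^B)^{-\beta'}\lesssim\delta\Lambda^{-1/B}.\qquad∎$$

Call a polynomial $P$ *$\kappa$-homogeneous* if $P(t^{\kappa_1}u,t^{\kappa_2}w)=tP(u,w)$ for $t>0$.

**Lemma 5.2.** Let $\psi_0=cu^m$ with $c\neq0$ and $m\ge2$, and let $u_0>0$. Let $\Phi_0=P$ be $\kappa$-homogeneous, of degree at least 2 in $w$, with $\kappa_2>m\kappa_1>0$. Suppose that $P(u_0,\cdot)$ vanishes to order at most $1/|\kappa|$ at $w_0$. Then, stably,
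$$N_\theta(\mu)\lesssim\delta\Lambda^{-\sigma_\kappa(\theta)}\qquad(2/3\le\theta\le1).$$

*Proof.* We have $2\le B\le\deg_wP\le1/\kappa_2$, so $\kappa_2\le1/B$ and $\kappa_1<1/4$. Since $\sigma_\kappa(2/3)\le\kappa_2$, Proposition 5.1(ii) settles $\theta=2/3$. It remains to show that $N_1(\mu)\lesssim\delta\Lambda^{-|\kappa|}$.

If $P_w(u_0,w_0)\ne0$, this follows from Proposition 5.1(i). If $P=P_w=0$ there, then $B\le1/|\kappa|$ by hypothesis, and (ii) applies. So assume $P\ne0$ and $P_w=0$ at $(u_0,w_0)$. We must bound $\iint e^{i\Psi}a\,du\,dw$ uniformly in $s_1,s_2$, where
$$\Psi=\Lambda\Phi(u,w)+s_1u+s_2\psi(u)+s_2\delta w.$$

Suppose $|s_2|\ge C_1\Lambda$, with $C_1$ large. Then (SP) applies with $L=|s_2|$, and the derivatives of $u_c$ are $O(1/C_1)$. Since $\tilde\Psi'=\Lambda\Phi_w(u_c(w),w)+s_2\delta$, we get $|\tilde\Psi^{(B)}|\gtrsim\Lambda$. The integral is $O(\Lambda^{-1/2-1/B})$, which suffices.

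Suppose $t=s_2/\Lambda\in[-C_1,C_1]$. Up to linear terms, $\Psi/\Lambda$ is a small perturbation of $P+tcu^m$. With $z=w-w_0(u/u_0)^{\kappa_2/\kappa_1}$, homogeneity gives
$$P+tcu^m=z^Bb_2(u,z)+g(u),\qquad g(u)=P(u_0,w_0)(u/u_0)^{1/\kappa_1}+tcu^m,$$
where $b_2(u_0,0)\neq0$. Since $1/\kappa_1>m$, the function $ug'''-(m-2)g''$ has no positive zero. So $g''$ and $g'''$ do not both vanish at $u_0$. Lemma 2.1 gives every decay below $1/3+1/B$, and $1/3+1/B>|\kappa|$. Compactness in $t$ completes the proof. ∎

## 6. The upper bound in Theorem 1

The flat case is trivial. By (P1) and taking adjoints, we may assume $\lambda\ge1$.

### 6.1. Homogeneous regions and case (A)

Let $\kappa$ be a positive weight such that $\kappa\cdot\alpha=1$ is a supporting line of $\mathcal N(\phi)$. Let $P$ be the sum of the Taylor terms on this line. Decompose into $\kappa$-dyadic shells, and rescale each shell by $\xi=(t^{\kappa_1}u,t^{\kappa_2}v)$. The phase becomes $\lambda t(P+o(1))$ as $t\to0$.

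Suppose that $P$ has stable decay $|\kappa|$ in $N_1$ on a compact set carrying the rescaled amplitudes. Then (P1), (P2) and (P4) bound the sum by
$$\sup_t\ t^{\theta|\kappa|}(1+\lambda t)^{-\theta|\kappa|}\le\lambda^{-\theta|\kappa|}. \tag{6.1}$$

If $|\kappa|\le1/2$, this stable decay holds wherever $P$ vanishes to order at most $1/|\kappa|$. To see this, use Euler's identities
$$\sum_j\kappa_jx_j\partial_jP=P,\qquad\sum_j\kappa_jx_j\partial_j\partial_iP=(1-\kappa_i)\partial_iP.$$
They show that $D^2P\ne0$ wherever $\nabla P\ne0$, and that $P=0$ wherever $\nabla P=0$. So some derivative of order between 2 and $1/|\kappa|$ is nonzero, and van der Corput's lemma applies.

Consider case (A). If $h\ge2$ and the principal face is compact, choose $\kappa$ so that $P$ is the principal part. Then $|\kappa|=1/h$, and $P$ vanishes to order at most $h$ off the origin. So (6.1) proves the theorem.

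If $h<2$ or the principal face is unbounded, then $N_1(e^{i\lambda\phi}a)\lesssim\lambda^{-1/h}$, without a logarithm, by [8, Theorem 1.1 and Lemma 1.5]. Now use (P1).

### 6.2. Case (N): reductions

The lowest point of $\mathcal N(\tilde\phi)$ on the line $\kappa^0\cdot\alpha=1$ is a vertex $(A_0,B_0)$, and
$$A_0+mB_0=(m+1)d,\qquad A_0<d<h\le B_0.$$
In particular $B_0\ge2$, $d\ge4/3$ and $B_0\le3d/2$. For admissible $\kappa$,
$$1\le\kappa_1A_0+\kappa_2B_0=(m+1)d\kappa_1+B_0(\kappa_2-m\kappa_1)\le\tfrac{3d}2\,\sigma_\kappa(2/3).$$
Hence $\sigma(2/3)=2/(3d)$. Since $\sigma(\theta)\le\theta/d$ for all $\theta$, interpolation reduces the theorem to $2/3\le\theta<1$. A supporting line at $(h,h)$ has admissible weight, so we also have $\sigma(\theta)\le\sigma(1)=1/h$.

Put $y=\xi_2-\psi(\xi_1)$. Split the multiplier into an inner and an outer part using the cutoff $\chi(y/(\varepsilon\xi_1^m))$. The constant $\varepsilon$ is fixed in §6.4, and $U$ is chosen afterwards.

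### 6.3. The outer part

We apply (6.1) with $\kappa=\kappa^0$. The rescaled amplitudes are uniformly smooth and stay away from the curve $v=cu^m$. We need stable decay $1/d$ for the principal part $P$ off this curve.

Let $u^Av^n$ be the term of $P$ of highest degree in $v$. Then $A+mn=(m+1)d$ and $d<B_0\le n\le2d$. So $A<d$, and the roots of $P(\pm1,\cdot)$ off the curve have multiplicity at most $n-B_0<d$. Thus $P$ vanishes to order less than $d$ off the curve. By §6.1, this suffices when $d\ge2$.

If $d<2$, then $n=B_0=2$ and $A\in\{0,1\}$. Up to a constant factor, $P=u^A(v-cu^m)^2$. If $A=1$ and $u=0$, the Hessian is nondegenerate and Lemma 2.1 applies.

At any other point $x$ off the curve, put $s=-\nabla P(x)$. Then $s_2\ne0$, and with $z=v-cu^m+s_2/(2u^A)$,
$$P+s_1u+s_2v=u^Az^2+g(u),\qquad g(u)=-\frac{s_2^2}{4u^A}+s_2cu^m+s_1u.$$

- If $A=0$, then $g^{(m)}\neq0$, and $\frac12+\frac1m>\frac1d$.
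- If $A=1$, then $g''$ and $g'''$ have no common zero, and $\frac12+\frac13>\frac1d$.

In both cases Lemma 2.1 gives the required decay. So the outer part has $N_\theta\lesssim\lambda^{-\theta/d}\le\lambda^{-\sigma(\theta)}$.

### 6.4. The inner part

By (P4) and reflection, it suffices to bound the part with $\xi_1\sim r$, uniformly in small $r>0$.

List the vertices of $\mathcal N(\tilde\phi)$ from $(A_0,B_0)$ downwards as $(A_l,B_l)$. For $l\ge1$, let the edge joining vertices $l-1$ and $l$ have weight $\kappa^l$, and let $P_l$ be the sum of the Taylor terms on it. Put $m_l=\kappa^l_2/\kappa^l_1$, so that $m=m_0<m_1<\cdots$. Let $l_*$ be the first index with $B_{l_*}\le h$.

Decompose dyadically into the regions $|y|\sim s$. Only $s\le C\varepsilon r^m$ occurs. Group these scales into pieces, and assign a scale $s$ to each piece.

- **Vertex pieces.** For $0\le l<l_*$, each dyadic $s$ with $\varepsilon^{-1}r^{m_{l+1}}<s\le C\varepsilon r^{m_l}$ is one piece.
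- **Edge pieces.** For $1\le l\le l_*$, the scales in $(C\varepsilon r^{m_l},\varepsilon^{-1}r^{m_l}]$ form one piece, with $s=r^{m_l}$.
- **The core.** If $B_{l_*}=h$, the remaining scales form one piece, with $s=C\varepsilon r^{m_{l_*}}$. If $B_{l_*}<h$, then $l_*\ge1$, and we add the remaining scales to the last edge piece.

For each piece, put
$$t=\max_{(i,j)\in\mathcal N(\tilde\phi)}r^is^j,\qquad\delta=s/r^m,\qquad\Lambda=\lambda t.$$
Under $\xi=(ru,r^mv)$ the piece takes the form (5.1), with $u\sim1$ and a uniformly smooth amplitude. The curve is $r^{-m}\psi(ru)$, which tends to $cu^m$ as $r\to0$. The phase is $\Phi=t^{-1}\tilde\phi(ru,sw)$.

The weight $\kappa$ defined by $r=t^{\kappa_1}$, $s=t^{\kappa_2}$ is admissible. Writing $\sigma=\sigma(\theta)$, we obtain
$$r^{(m+1)\theta}\delta=t^{\sigma_\kappa(\theta)}\le t^\sigma.$$
So if the rescaled piece has $N_\theta\lesssim\delta(1+\Lambda)^{-\beta}$, then the original piece has
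$$N_\theta\lesssim\lambda^{-\sigma}\Lambda^\sigma(1+\Lambda)^{-\beta}. \tag{6.2}$$
The bounds of §5 extend in this form to $\Lambda<1$, by absorbing $e^{i(\Lambda-1)\Phi}$ into the amplitude.

For small $r$, all the numbers $t$ are bounded below by a fixed power of $r$. Hence a Taylor remainder of $\tilde\phi$ of sufficiently high order contributes $o(1)$ to $\Phi$ in $C^n$. So only finitely many monomials need to be compared.

*Vertex pieces.* Here $|w|\sim1$ and $\delta\lesssim\varepsilon$, and
$$\Phi=c_lu^{A_l}w^{B_l}+O(\varepsilon)+o(1),\qquad c_l\ne0,\quad B_l\ge2.$$
For small $\varepsilon$, Proposition 5.1(i) applies with $B=2$ and gives $\beta=0.9\,\theta$. We have $0<\sigma\le3\theta/4<\beta$. For each $l$, the values of $\Lambda$ form a geometric progression. So the bounds (6.2) sum to $O(\lambda^{-\sigma})$.

*The core.* The same expansion holds, with $B_{l_*}=h\ge2$ and $|w|\lesssim1$. For small $\varepsilon$, Proposition 5.1(ii) gives $\beta=1/h\ge\sigma$. We now fix $\varepsilon$.

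*Edge pieces.* Here $\Phi\to P_l$ and $\delta\to0$ as $r\to0$, and $\deg_wP_l=B_{l-1}\ge2$. We check the multiplicity hypothesis of Lemma 5.2.

If $B_l\ge h$, the piece stays away from $w=0$. Since $B_{l-1}\le1/\kappa_2^l\le2/|\kappa^l|$ and $h\ge1/|\kappa^l|$, the nonzero roots of $P_l(1,\cdot)$ have multiplicity at most $B_{l-1}-B_l\le1/|\kappa^l|$.

If $B_l<h$, the edge is the principal face of $\tilde\phi$. Adaptedness then bounds the multiplicities of all real roots by $h=1/|\kappa^l|$.

So Lemma 5.2 gives $\beta=\sigma_{\kappa^l}(\theta)\ge\sigma$. There are boundedly many edge and core pieces, and each is $O(\lambda^{-\sigma})$ by (6.2). This proves the upper bound in Theorem 1. ∎

## 7. Sharpness, and Theorems 2 and 3

**Knapp sets.** Let $\beta>\sigma(\theta)$. We construct rectangles $R_\varepsilon$ centred at $0$ and shrinking to $0$, and sets $E_\varepsilon\subset R_\varepsilon$, such that
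$$|\phi|\lesssim\varepsilon\ \text{ on }E_\varepsilon,\qquad|E_\varepsilon|\,|R_\varepsilon|^{\theta-1}\varepsilon^{-\beta}\to\infty\quad(\varepsilon\to0). \tag{7.1}$$

In case (N), choose a positive admissible $\kappa$ with $\sigma_\kappa(\theta)<\beta$. Take
$$E_\varepsilon=\{|\xi_1|\le\varepsilon^{\kappa_1},\ |\xi_2-\psi(\xi_1)|\le\varepsilon^{\kappa_2}\},\qquad R_\varepsilon=\{|\xi_1|\le\varepsilon^{\kappa_1},\ |\xi_2|\le C\varepsilon^{m\kappa_1}\}.$$
Then $|E_\varepsilon||R_\varepsilon|^{\theta-1}\sim\varepsilon^{\sigma_\kappa(\theta)}$.

In the other cases, choose a positive $\kappa$ with $\theta|\kappa|<\beta$ and $\kappa\cdot\alpha\ge1$ on $\mathcal N(\phi)$. Take $E_\varepsilon=R_\varepsilon=\{|\xi_1|\le\varepsilon^{\kappa_1},\ |\xi_2|\le\varepsilon^{\kappa_2}\}$.

**Sharpness in Theorem 1.** Since $\sigma(\theta)\le\theta<1$, it suffices to exclude a decay rate $\beta\in(\sigma(\theta),1)$. By (P3) we may assume $a\ge0$.

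Test the operator on both sides with the inverse Fourier transform of a real bump $\eta_\varepsilon$ that is adapted to $R_\varepsilon$ and equals 1 on it. Decay $\beta$ would give
$$\Big|\int e^{i\lambda\phi}a\eta_\varepsilon^2\Big|\lesssim|R_\varepsilon|^{1-\theta}|\lambda|^{-\beta}.$$
Integrating against $\varepsilon e^{-\varepsilon^2\lambda^2}d\lambda$ yields
$$|E_\varepsilon|\lesssim\int e^{-\phi^2/(4\varepsilon^2)}a\eta_\varepsilon^2\lesssim|R_\varepsilon|^{1-\theta}\varepsilon^\beta.$$
This contradicts (7.1). ∎

**Proof of Theorem 2.** Up to a linear function, $\varphi(\xi)=\xi_3\phi_\omega(\xi'/\xi_3)$ near the ray through $\omega$. Let $b(\xi)=a(\xi'/\xi_3)\chi_1(\xi_3)$, where $a$ is as in Theorem 1 and $\chi_1\in C_c^\infty(0,\infty)$. Put $T=e^{i\lambda\varphi(D)}b(D)$.

For fixed $\xi_3$, Theorem 1 and (P2) bound the resulting planar multiplier by $C\lambda^{-\sigma^\omega(\theta)}$. Let $\mathcal F_3$ be the Fourier transform in the last variable. The inequalities of Hausdorff–Young, Minkowski and Hölder give
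$$\|Tf\|_{p'}\lesssim\|\mathcal F_3Tf\|_{L^p_{\xi_3}L^{p'}_{x'}}\lesssim\lambda^{-\sigma^\omega(\theta)}\|\mathcal F_3f\|_{L^p(\mathbb R^2\times\operatorname{supp}\chi_1)}\lesssim\lambda^{-\sigma^\omega(\theta)}\|f\|_p.$$
By (P2) and (P3), the part of $M_k$ at frequency $\lambda$ has norm $O(\lambda^{3\theta-k-\sigma^\omega(\theta)})$. Low frequencies are bounded by (P1). Now (P4) proves sufficiency, endpoint included.

Conversely, suppose that $M_k$ is bounded, with $a_k=|\xi|^{-k}$ for large $\xi$ near the ray. By (P2) and (P3),
$$N_\theta(e^{i\lambda\varphi}b)\lesssim\lambda^{k-3\theta}$$
for a nonnegative bump $b$ near $\omega$. Repeat the preceding sharpness argument with the set $\{\xi'/\xi_3\in E_\varepsilon,\ |\xi_3-1|\le c\}$, which lies in the box $2R_\varepsilon\times[1/2,2]$. This gives $3\theta-k\le\sigma^\omega(\theta)$.

The global statement follows by a conic partition of unity. ∎

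**Remark.** In the normalization of [5], $\Sigma$ is the graph $\xi_3=1+g(\xi')$, with $g(0)=0$ and $\nabla g(0)=0$. Put $\eta=\xi'/(1+g(\xi'))$. Then
$$\phi_\omega(\eta)=-\frac{g(\xi')}{1+g(\xi')}.$$
Since $\xi'-\eta=g(\xi')\eta$, the difference $g(\xi')-g(\eta)$ is $g(\xi')$ times a smooth function vanishing at $0$. So $\phi_\omega$ is $g$ times a nonvanishing smooth function. The two have the same Newton polygon in all coordinates, and hence the same exponent $\sigma$.

**Proof of Theorem 3.** Let $\theta=1-2/r$, and suppose $2/q\le\sigma(\theta)$. Then $q>2$. The case $q=\infty$ is Bernstein's inequality. For $q<\infty$, Theorem 1 gives
$$\|e^{it\phi(D)}|a|^2(D)\|_{r'\to r}\lesssim|t|^{-2/q}.$$
The estimate follows by the $TT^*$ argument and the Hardy–Littlewood–Sobolev inequality.

Conversely, suppose $2/q>\sigma(\theta)$. Use (7.1) with $\beta=2/q$, and take $\hat f=1_{E_\varepsilon}/a$. The solution has size $\gtrsim|E_\varepsilon|$ when $|t|\le c/\varepsilon$ and $x$ lies in a rectangle of area $\sim|R_\varepsilon|^{-1}$. The estimate would force $|E_\varepsilon||R_\varepsilon|^{\theta-1}\lesssim\varepsilon^{2/q}$, contradicting (7.1). ∎
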